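\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\renewcommand{\H}{\mathscr H}
\renewcommand{\div}{\operatorname{div}}

\title[Fine structure of solutions with finite entropy production]{On Lebesgue points and entropy concentration for scalar conservation laws with finite entropy production}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider bounded solutions with finite entropy production of $\div f(u)=0$ in $\R^d$, with $f\in C^d$ nonlinear on every interval. For slowly varying $\omega$, we show that the non Lebesgue points of all such solutions are negligible for the Hausdorff gauge $r^{d-1}\omega(r)$ if and only if $\int_0\omega^{1/d}\,dr/r<\infty$. In particular the conjecture that $\H^{d-1}$-a.e.\ point outside the jump set is a Lebesgue point is false, also for the Burgers and eikonal equations. We also show that in two or more space dimensions the entropy production need not be concentrated on the jump set.
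\end{abstract}
\maketitle

\section{Introduction}
This paper concerns bounded weak solutions of $\partial_tu+\div_xF(u)=0$ in $d-1\ge1$ space dimensions. With time as first coordinate and $f(v)=(v,F(v))$, the equation reads
\begin{equation}\label{CL}
\div f(u)=0\qquad\text{in }\Omega\subset\R^d,
\end{equation}
and in this form we allow any flux $f:\R\to\R^d$. For $\eta$ convex and $q'=\eta'f'$ set $\mu_\eta:=\div q(u)$. Entropy solutions are those with $\mu_\eta\le0$ \cite{Kru}. A bounded function for which every $\mu_\eta$ is a locally finite measure is a \emph{quasi-solution}. If it also solves \eqref{CL}, it is a \emph{weak solution with finite entropy production}. These solutions occur in large deviations \cite{BBMN} and in the Aviles--Giga problem \cite{DLO}.

Three nonlinearity conditions will appear, each stronger than the previous one. For every unit vector $\xi$:
\begin{itemize}
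\item[(N)] $\xi\cdot f$ is not constant on any interval;
\item[(GN)] the set $\{\xi\cdot f'=0\}$ is Lebesgue negligible;
\item[(P)] $|\{|\xi\cdot f'|<\delta\}|\le C\delta^\alpha$ for all $\delta>0$, on the relevant range of values.
\end{itemize}
Under (GN), De Lellis, Otto and Westdickenberg \cite{DOW} found a $(d-1)$-rectifiable jump set $J$ on which $u$ has traces and off which $u$ has vanishing mean oscillation. The analogy with $BV$ functions suggests two further properties:
\begin{itemize}
\item[(A)] $\H^{d-1}(S_u\setminus J)=0$, where $S_u$ is the set of non Lebesgue points of $u$;
\item[(B)] if $u$ solves \eqref{CL}, every $\mu_\eta$ is concentrated on $J$.
\end{itemize}

For entropy solutions, (A) was proved under (P) by Silvestre \cite{Sil}. Without a sign on $\mu_\eta$, the best result known to us is $\dim_{\H}S_u\le d-1$. It is due to Lamy and Otto \cite{LO} for the Burgers equation, to Marconi \cite{Mar} for $C^2$ fluxes satisfying (P), and to Lamy and Marconi \cite{LM} for the eikonal equation. Property (A) is left open in \cite{Mar}, and for the eikonal equation it is Conjecture 1(b') of De Lellis and Otto \cite{DLO}.

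Property (B) is known in one space dimension. See \cite{DLR,BM} for entropy solutions, \cite{MarB} for solutions of the Burgers equation with finite entropy production, and \cite{AMT} for nondegenerate fluxes. The last paper records the multidimensional case as open.

Our first two theorems determine the size of $S_u$. Let $\omega:(0,1]\to(0,\infty)$ be continuous and nondecreasing, and let $\H^g$ be the Hausdorff measure with gauge $g(r):=r^{d-1}\omega(r)$.

\begin{theorem}\label{T1}
Let $f\in C^d(\R,\R^d)$ satisfy \textup{(N)}, and assume
\begin{equation}\label{Dini}
\int_0^1\omega(r)^{1/d}\,\frac{dr}r<\infty .
\end{equation}
Then $\H^g(S_u)=0$ for every quasi-solution $u$.
\end{theorem}

\begin{theorem}\label{T2}
Let $f\in C^d(\R,\R^d)$ satisfy \textup{(N)}. Assume that \eqref{Dini} fails and that $\omega(2r)/\omega(r)\to1$ as $r\to0$. Then there are a bounded weak solution $u$ of \eqref{CL} on $\R^d$ with finite entropy production and a compact set $E\subset S_u\setminus J$ which is not $\sigma$-finite for $\H^g$. Moreover $u$ has vanishing mean oscillation at every point of $E$.
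\end{theorem}

Thus the gauge $r^{d-1}|\log r|^{-p}$ annihilates $S_u$ for all $u$ exactly when $p>d$, whatever the flux. Condition (N) cannot be dropped: if $\xi\cdot f$ is constant on an interval, every function of $\xi\cdot x$ with values there is a solution with $\mu_\eta=0$. For $C^2$ fluxes satisfying (P) we obtain a logarithmic gauge with a non-sharp exponent (Corollary \ref{C2}).

Taking $\omega\equiv1$ shows that (A) fails for every flux as above and in every dimension. For $f(v)=(\cos v,\sin v)$, the field $m=f(u)$ solves $|m|=1$, $\div m=0$, and its entropy productions are differences of measures $\mu_\eta$. So the conjecture of De Lellis and Otto, as recalled in \cite{LM}, is false too.

Our third result is that (B) fails as soon as there are two space dimensions.

\begin{theorem}\label{T3}
\textup{(a)} For every $d\ge3$ there is a flux $f=(v,F(v))\in C^\infty$ satisfying \textup{(GN)}, and a bounded weak solution with finite entropy production on $(0,1)\times\R^{d-1}$, such that $\mu_{v^2/2}$ is not concentrated on any $(d-1)$-rectifiable set.

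\textup{(b)} There is $d_0$ such that for $d\ge d_0$ the same holds for the Burgers flux $f(v)=(v,v^2/2,\dots,v^d/d)$, which satisfies \textup{(P)}.
\end{theorem}

We do not decide (B) for entropy solutions in several space dimensions, for the eikonal equation, or for the Burgers flux with $3\le d<d_0$.

Several tools are borrowed. Transport along $d$ characteristic directions comes from \cite{Mar}. The anisotropic scaling of the Burgers flux was exploited in \cite{Sil}. Sums of weak shocks were used as extremal examples in \cite{DLW}. The set $E$ is an iterated Venetian blind, compare \cite{Fal}, and laminates and pipes are familiar from convex integration.

\textbf{Structure of the paper.} Section \ref{S2} fixes the setting and Section \ref{S3} contains an oscillation estimate. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

\section{Preliminaries and setting}\label{S2}
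\subsection{Quasi-solutions}
We use the kinetic formulation of \cite{LPT} in the following form.
\begin{proposition}[\cite{DOW}; see also {\cite[Section 2]{Mar}}]
If $f\in C^2$ and $u$ is a quasi-solution, there is a locally finite measure $\mu$ on $\Omega\times\R$ with
$f'(v)\cdot\nabla_x\mathbf 1_{\{u(x)>v\}}=\partial_v\mu$.
\end{proposition}
Let $\nu$ be the $x$-marginal of $|\mu|$. The jump set is $J:=\{x:\limsup_{r\to0}r^{1-d}\nu(B_r(x))>0\}$, and it is $\sigma$-finite for $\H^{d-1}$.

Set $\mu^v[u]:=\div f(\max(u,v))$. On a bounded interval, $q=\int f(\max(\cdot,v))\,d\eta''(v)$ up to a constant and a multiple of $f$. By lower semicontinuity we get the following criterion.

\begin{lemma}\label{crit}
Let $u_k$ be uniformly bounded weak solutions with $u_k\to u$ in $L^1_{\rm loc}$. If $\sup_{k,v}|\mu^v[u_k]|(K)<\infty$ for all compact $K$, then $u$ is a weak solution with finite entropy production.
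\end{lemma}

We also need Frostman's lemma \cite[Section II]{Car}: a Borel set with positive $\H^g$ measure has a compact subset carrying a measure $\sigma\ne0$ with $\sigma(B_r(x))\le g(r)$ for all $x$ and $r\le1$.

\subsection{Rescaling}
For $f\in C^d$ define matrices by their columns:
\[
A(v,h):=\Big(hf'(v),\ \frac{h^2}{2!}f''(v),\ \dots,\ \frac{h^d}{d!}f^{(d)}(v)\Big),\qquad W(v):=A(v,1).
\]
Functions whose Wronskian vanishes on an interval are linearly dependent on a subinterval. Hence (N) implies that $\det W\ne0$ on a dense open set. Call a compact nondegenerate interval $V$ in this set \emph{regular}. By Taylor's formula, uniformly for $v\in V$,
\begin{equation}\label{resc}
f_{v,h}(s):=A(v,h)^{-1}\big(f(v+hs)-f(v)\big)\longrightarrow \mathbf m(s):=(s,s^2,\dots,s^d)\quad\text{in }C^d_{\rm loc}
\end{equation}
as $h\to0$. The substitution $x=x_0+\ell A(v,h)X$, $u=v+hw$ turns the flux $f$ into $f_{v,h}$. We also note that
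\begin{equation}\label{trans}
A(v,h)^{-1}A(v+hs,\theta h)\quad\text{has columns}\quad \theta^kf_{v,h}^{(k)}(s)/k!,\quad k=1,\dots,d.
\end{equation}

\section{An oscillation estimate}\label{S3}
\begin{lemma}\label{poinc}
Let $b:[-1,1]\to\R^d$ be $M$-Lipschitz with $|b|\le M$, and let $\max_I|\xi\cdot b|\ge|I|^m/M$ for all subintervals $I$ and unit vectors $\xi$. There are $N=N(d,m)$ and $C=C(d,m,M)$ with the following property. If $\e\in(0,1)$, $\Lambda=C\e^{-N}$, and $w:B_\Lambda\to[-1,1]$ satisfies $b(s)\cdot\nabla\mathbf 1_{\{w>s\}}=\partial_s\mu$ in $B_\Lambda\times(-1,1)$, then
\[
\inf_{c\in\R}\fint_{B_1}|w-c|\le\e+\Lambda\,|\mu|(B_\Lambda\times(-1,1)).
\]
\end{lemma}
\begin{proof}
Let $\nu$ be the $x$-marginal of $|\mu|$ and $\chi=\mathbf 1_{\{w>s\}}$. A subscript $r$ denotes convolution in $x$ with a standard mollifier $\rho_r$. Set $n=3md+2$. We claim that for $\tau\in(0,1)$ and $|z|\le2r$,
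\begin{equation}\label{two}
|w_r(x+z)-w_r(x)|\le C\tau+C\tau^{-n}r^{1-d}\nu(B_{Cr\tau^{-n}}(x)).
\end{equation}

Fix $s\in(-1,1-\tau)$ and divide $[s,s+\tau]$ into $2d+1$ equal parts. Choose $s_i$ in the $2i$-th part so that $b(s_i)$ has distance at least $c\tau^m$ from the span of $b(s_1),\dots,b(s_{i-1})$. By Cramer's rule $z=\sum t_ib(s_i)$ with $|t_i|\le Cr\tau^{-md}$.

Let $\beta=c\tau^{md+1}$. Take probability densities $\psi_i$ supported within $\beta$ of $s_i$, with $|\psi_i'|\le C\beta^{-2}$, and put $\phi_i=\int\chi_r(\cdot,s')\psi_i(s')ds'$. Then $\chi_r(\cdot,s)\ge\phi_1\ge\dots\ge\phi_d\ge\chi_r(\cdot,s+\tau)$, and the equation gives
\[
|b(s_i)\cdot\nabla\phi_i(y)|\le C\beta/r+C\beta^{-2}r^{-d}\nu(B_r(y)).
\]
With $x_0=x$ and $x_i=x_{i-1}+t_ib(s_i)$ we have
\[
\chi_r(x+z,s+\tau)-\chi_r(x,s)\le\sum_i\big(\phi_i(x_i)-\phi_i(x_{i-1})\big),
\]
and this sum is bounded by the right side of \eqref{two}. Integrating in $s$ and exchanging $x$ with $x+z$ proves the claim.

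Let $N=n(d+1)$. Compare both $w_r$ and $w_{r/2}$ with $w*\rho_r*\rho_{r/2}$, using \eqref{two} with $\tau r^{1/(2N)}$ in place of $\tau$, and integrate in $x$. For $r\le1$ this gives
\[
\|w_r-w_{r/2}\|_{L^1(B_1)}\le C\tau r^{1/(2N)}+C\tau^{-N}r^{1/2}\nu(B_{C\tau^{-n}}).
\]
Sum over dyadic $r$, bound $w_1-w_1(0)$ on $B_1$ by \eqref{two}, and take $\tau=\e/C$.
\end{proof}

\begin{corollary}\label{C2}
If $f\in C^2$ satisfies \textup{(P)}, there is $p=p(d,\alpha)$ such that $\H^g(S_u)=0$ for $g(r)=r^{d-1}|\log r|^{-p}$ and every quasi-solution $u$.
\end{corollary}
\begin{proof}
Lemma \ref{poinc} applies with $m=1/\alpha$. By Vitali's lemma, $\nu(B_r(x))=O(g(r))$ at $\H^g$-a.e.\ $x$. At such a point take $\e=k^{-2}$. The mean oscillation on $B_{2^{-k}}(x)$ is then $O(k^{-2}+k^{2Nd-p})$. For $p>2Nd+1$ this is summable, so $x$ is a Lebesgue point.
\end{proof}

\section{Structure of quasi-solutions}\label{S4}
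We prove Theorem \ref{T1}. Fix a regular interval $V$ and a small power of two $h_*$. For $v\in V$ and $h\le h_*$ consider the ellipsoids
\[
\E(v,h,\ell):=\ell h^{-1}A(v,h)B_1 .
\]
They have volume comparable to $\ell^dh^{d(d-1)/2}$ and contain $B_{c\ell h^{d-1}}$. By \eqref{trans} there is $K\ge1$ such that
\begin{equation}\label{engulf}
\E(v',h',\ell')\subset K\E(v,h,\ell)\qquad\text{if }v,v'\in V,\ |v'-v|\le2h,\ h'\le h,\ \ell'\le\ell .
\end{equation}

By \eqref{Dini} the nonincreasing sequence $\alpha_k=\omega(2^{-k})^{1/d}$ is summable. Choose powers of two $h_k$ with
\begin{equation}\label{hk}
h_{k+1}\in\{h_k,h_k/2\},\qquad\sum h_k<\infty,\qquad\alpha_k/h_k\to0 .
\end{equation}
For instance, let $\beta_k=\sum_m\alpha_{\max(k,k_m)}$ with $k_m$ increasing fast, and round up $\max_{i\le k}2^{i-k}\beta_i$.

Let $H_k$ be the set of powers of two in $[h_k,h_*]$, let $T_{v,h}$ be the truncation to $[v-h,v+h]$, and put
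\[
O(x,v,h,k):=\frac1h\inf_{c}\fint_{x+K\E(v,h,2^{-k})}|T_{v,h}u-c| .
\]

\begin{lemma}\label{maxl}
Let $\sigma$ have compact support in $\Omega$ and satisfy $\sigma(B_r(x))\le g(r)$. Then for $\sigma\otimes\mathscr L^1$-a.e.\ $(x,v)\in\Omega\times V$,
\begin{equation}\label{good}
\lim_{k\to\infty}\max_{h\in H_k}O(x,v,h,k)=0 .
\end{equation}
\end{lemma}
\begin{proof}
For $h_*$ small, $b=f_{v,h}'$ satisfies the hypotheses of Lemma \ref{poinc} with $m=d-1$ and $M=M(d)$. Indeed, by \eqref{resc} the Taylor polynomial of degree $d-1$ of $\xi\cdot b$ at a point of $I$ has a coefficient bounded below, and the remainder is $o(1)|I|^{d-1}$.

Write $\E=\E(v,h,2^{-k})$. After rescaling, the lemma gives for each $\e>0$ a number $\Lambda$ such that $O\le\e+\Lambda\Theta$, where
\[
\Theta:=\frac{2^{-k}}{h^2}\,\frac{|\mu|(P)}{|\E|},\qquad P:=(x+\Lambda\E)\times(v-h,v+h).
\]

Fix $\Lambda$, $\delta>0$, an integer $j\ge0$ and a large $k_0$. Let $Z_j$ be the set of $(x,v)\in\operatorname{supp}\sigma\times V$ such that $\Theta>\delta$ for some $k\ge k_0$ with $h=2^jh_k\le h_*$. Select a maximal disjoint family of the corresponding sets $P$, in order of increasing $k$. By \eqref{engulf}, $Z_j$ is covered by the enlargements
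$P^*=(x+(1+K)\Lambda\E)\times(v-2h,v+2h)$ of the selected sets. Covering the ellipsoid by balls of radius $r=c2^{-k}h^{d-1}$, we obtain
\[
(\sigma\otimes\mathscr L^1)(P^*)\le Ch\,|\E|\,\frac{\omega(r)}r\le\frac C\delta\,\frac{\omega(2^{-k})}{h^d}\,|\mu|(P).
\]
Hence $(\sigma\otimes\mathscr L^1)(Z_j)\le C\delta^{-1}2^{-jd}\sup_{k\ge k_0}(\alpha_k/h_k)^d$. Sum over $j$ and let $k_0\to\infty$. We find that $\max_{h\in H_k}\Theta\to0$ almost everywhere, for each $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
A point $x$ lies in $S_u$ exactly when the approximate lower and upper limits satisfy $u^-(x)<u^+(x)$. Suppose $\H^g(S_u)>0$. Then there is a regular interval $V$ for which the Borel set $\{x:V\subset(u^-(x),u^+(x))\}$ has positive $\H^g$ measure. Shrinking $V$, we may assume $|V|\le h_*$. By Frostman's lemma and Lemma \ref{maxl}, this set contains a point $x$ such that \eqref{good} holds for a.e.\ $v\in V$.

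Let $M(v,h,k)$ be a median of $u$ on $x+\E(v,h,2^{-k})$. Medians commute with truncations, and the distance of a median from a constant $c$ is at most twice the mean distance of the function from $c$. By \eqref{engulf} and \eqref{good} there are therefore $k_0$ and a non-negligible set $G\subset V$ of values satisfying \eqref{good} such that
\begin{equation}\label{step}
|T_{v,h}M(v',h',k')-T_{v,h}M(v,h,k)|\le h/10
\end{equation}
whenever $v\in G$, $k\ge k_0$, $h\in H_k$, $v'\in V$, $|v'-v|\le2h$, $h'\in\{h,h/2\}$ and $k'\in\{k,k+1\}$. For $k\ge k_0$ define
\[
G_k:=\{v\in G:|M(v,h_k,k)-v|\le h_k/5\}.
\]

Step 1. Every $v\in G$ belongs to infinitely many $G_k$. Fix a power of two $h\le h_*$ with $v+h<u^+(x)$. The set $\{u>v+h\}$ has positive upper density at $x$. Together with \eqref{good}, this gives $M(v,h,k)\ge v+h/2$ for infinitely many $k$. By \eqref{step} this inequality passes from $h$ to $h/2$, and so on down to $h_k$. Thus $M(v,h_k,k)>v$ infinitely often, and symmetrically $M(v,h_k,k)<v$ infinitely often. If the sign of $M(v,h_k,k)-v$ changes between $k$ and $k+1$, then \eqref{step} shows that $v\in G_k$.

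Step 2. The diameter of $G_k$ is at most $h_k$. Let $v\in G_k$. By \eqref{step} and induction on increasing $h$, we have $|M(v,h,k)-v|\le h/5$ for all $h\in H_k$. Suppose $v,v'\in G_k$ and $|v-v'|\ge h_k$, and pick $h\in H_k$ with $h\le|v-v'|\le2h$. Then the left side of \eqref{step}, with $h'=h$ and $k'=k$, is at least $3h/5$. This is impossible.

Since $\sum h_k<\infty$, the Borel--Cantelli lemma shows that $G$ is negligible, a contradiction.
\end{proof}

\section{Non Lebesgue points outside the jump set}\label{S5}
\subsection{Changing a laminate}
Let $\iota:\R\to\{1,\dots,d\}$ be $d$-periodic with $\iota=k$ on $(k-1,k)$. Let $\tilde f$ be a flux close to $\mathbf m$ and let $s_1<\dots<s_d$. Denote by $n$ the normal to the hyperplane through the points $\tilde f(s_k)$, normalized by $n_d=1$. The \emph{laminate with states $s_k$} is the weak solution $x\mapsto s_{\iota(n\cdot x-3/4)}$. For $\tilde f=\mathbf m$ we have $n\cdot(\mathbf m(s)-\mathbf m(s_1))=\prod_k(s-s_k)$.

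\begin{lemma}\label{gadget}
There are $\kappa,\eta,\e\in(0,1)$ and $R,C>2$, depending only on $d$, with the following property. Let $\tilde f$ be continuous with $|\tilde f-\mathbf m|\le\eta$ on $[0,d+1]$. Let $|s_k-k-\varsigma\kappa|\le\eta$ for all $k$, with a fixed sign $\varsigma=\pm1$. Let $U$ and $U'$ be the laminates with states $k$ and $s_k$ respectively. Then for every $\lambda\in(0,1)$ there is a weak solution $w:\R^d\to[0,d+1]$ with
\[
w=U\ \text{ outside }B_{R-1},\qquad w=U'(\cdot/\lambda)\ \text{ in }B_\e,\qquad|Dw|(B_R)\le C/\lambda .
\]
\end{lemma}
\begin{proof}
We modify $U$ on a closed pipe made of two tubes. The parameters are chosen in the order $\kappa\ll1$, $\eta\ll\kappa$, $\rho\ll\kappa$, $\delta\ll\rho$, $\e\ll\delta$.

Let $n,n'$ be the normals of $U,U'$. Use the coordinates $y=(x_1,\dots,x_{d-1})$ and $z=n\cdot x+d-3/4$, so that $U=\iota(z)$. Let $F$ collect the first $d-1$ components of $\tilde f$, and let $p(s)=n\cdot(\tilde f(s)-\tilde f(1))$. The number $\varrho:=p(s_1)$ is comparable to $\kappa$ in absolute value. By the intermediate value theorem there are $s_k^\pm=k+O(\kappa)$ with $p(s_k^\pm)=\pm\varrho$ and $s_1^+=s_1$.

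Step 1. The tubes. Let $\tau_1^0=\tau_d^0=1/2$, and $\tau_k^0=1$ for the other $k$. For $\tau$ close to $\tau^0$ with $\sum\tau_k=d-1$, let $k(z)$ take the values $d,d-1,\dots,1$ on consecutive intervals of lengths $\tau_d,\dots,\tau_1$ filling $[1/2,d-1/2]$. Extend it constantly beyond the ends. Define
\[
\Gamma_\pm'(z)=\pm\varrho^{-1}\big(F(s^\pm_{k(z)})-F(\iota(z))\big),\qquad\Gamma_\pm(1/2)=0 .
\]
Put $w=s^\pm_{k(z)}$ in the tube $T_\pm=\{|y-\Gamma_\pm(z)|<\rho\}$. There $\tilde f(w)-\tilde f(U)=\pm\varrho(\Gamma_\pm',1)$. This field, extended by zero outside $T_\pm$, is divergence free along the tube.

Step 2. Insertion of $U'$. Near the point $\bar x$ of its axis with $z=d-3/4$, the tube $T_+$ is a cylinder with value $s_1$ in the background $d$. The number $n'\cdot(\tilde f(s_k)-\tilde f(d))$ does not depend on $k$ and is comparable to $\kappa$ in absolute value. In the slab $|n'\cdot(x-\bar x)|<\delta$, let the incoming section of the cylinder flow along $\tilde f(U'((x-\bar x)/\lambda))-\tilde f(d)$. On the set swept out put $w=U'((x-\bar x)/\lambda)$.

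This flow translates the section, so beyond the slab we can resume with the value $s_1$. The divergence remains zero. The only effect on the rest of $T_+$ is a shift $\Delta$ in $y$, which we include as a jump of $\Gamma_+$. It does not depend on $\tau$, and $|\Delta|\le C(\kappa)\delta\le1$. The set swept out contains $B_\e(\bar x)$.

Step 3. Closing the pipe. The condition $\Gamma_+=\Gamma_-$ at $z=d-1/2$ reads
\[
\sum_k\tau_k\frac{F(s_k^+)+F(s_k^-)}2=\sum_k\tau_k^0F(k)-\frac{\varrho\Delta}2 .
\]
The points $F(k)$ are uniformly affinely independent, so there is a solution $\tau=\tau^0+O(\kappa)$ with $\sum\tau_k=d-1$. The first component of $\frac\varrho2(\Gamma_+-\Gamma_-)$ equals $\int_{1/2}^z(d+1-2\iota)+O(\kappa)$. This integral is concave, vanishes at both ends and is positive in between. So the tubes are disjoint except near $z=1/2$ and $z=d-1/2$, where they are cylinders with crossing axes.

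Near $z=1/2$ write $\Gamma_\pm=\zeta c_\pm$ with $\zeta=z-1/2$, and let $\bar c=(c_++c_-)/2$. On the hyperplane $(y-\zeta\bar c)\cdot(c_+-c_-)=0$ we have $|y-\zeta c_+|=|y-\zeta c_-|$, so both cylinders have the same section there. Cut them along it and keep the upper halves, which lie on opposite sides. The two fields differ by $2\varrho(\bar c,1)$, which is tangent to the hyperplane, so no divergence is created. Do the same at $z=d-1/2$, keeping the lower halves.

Put $w=U$ outside the pipe. Then $\div\tilde f(w)=0$, and the interfaces in a bounded region have area $O(1/\lambda)$. A translation in $y$ moves $\bar x$ to the origin and preserves $U$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
After a linear change of variables there is a regular interval $V$ on which the leading $(d-1)\times(d-1)$ block $W'$ of $W$ is invertible. Let $\pi$ be the projection along $e_d$. Let $\hat A(v,h)$ be $A(v,h)$ with last column replaced by $h^d(\det W/\det W')e_d$. The change in this column lies in the span of the other columns, so $A^{-1}\hat A=I+O(h)$.

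Step 1. Parameters. Let $\lambda=\lambda(d)$ be small and $\theta=2^{-d}\lambda$. Define
\[
\alpha_j=\omega(\theta^j)^{1/d},\qquad S_j=\alpha_0+\dots+\alpha_j,\qquad h_j=\alpha_j/S_j .
\]
The assumptions give $S_j\to\infty$, $h_j\downarrow0$, $h_{j+1}/h_j\to1$ and $\sum h_j=\infty$. We use only indices $j\ge j_0$, with $j_0$ large. Choose integers $L_j$ comparable to $S_j\alpha_j^{-d}$, with $L_{j_0}=1$ and $L_{j+1}/L_j\in\{1,2\}$. Since $d\ge2$,
\begin{equation}\label{Lh}
L_jh_j^d\le C/S_j .
\end{equation}
Let $v_{j+1}=v_j\pm\kappa h_j$ sweep back and forth across a fixed interval in the interior of $V$.

Put $A_j=\hat A(v_j,h_j)$ and $f_j(s)=A_j^{-1}(f(v_j+h_js)-f(v_j))$. By \eqref{resc} and \eqref{trans}, $f_j$ is $C^1$-close to $\mathbf m$, and the matrices $A_j^{-1}A_{j+1}$ and their inverses are bounded in terms of $d$. Write $\pi A_j=A_j'\pi$. Let $\mathcal Q_j$ be the lattice tiling of $\R^{d-1}$ by translates of $\frac\e{4d}\lambda^jA_j'[-1,1)^{d-1}$, and let $q_j$ be the volume of a tile. The \emph{parent} of a tile of $\mathcal Q_{j+1}$ is the tile of $\mathcal Q_j$ containing its center.

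Step 2. Construction. Let $U_j$ be the laminate of $f_j$ with states $1,\dots,d$. A \emph{cell} of generation $j$ over $Q\in\mathcal Q_j$ is an ellipsoid $K=x_K+\lambda^jA_j\bar B_R$ such that $\pi x_K$ is the center of $Q$ and
\[
u_j(x)=v_j+h_jU_j\big(\lambda^{-j}A_j^{-1}(x-x_K)\big)\qquad\text{on }K .
\]
We start from a global laminate $u_{j_0}$ and one cell.

In each cell $K$ of generation $j$ apply Lemma \ref{gadget} with $\tilde f=f_j$, $s_k=\pm\kappa+kh_{j+1}/h_j$ and parameter $\lambda(1+o(1))$. The parameter is chosen so that the resulting solution $u_{j+1}$ is a translate of the laminate of generation $j+1$ on $K^\circ:=x_K+\lambda^jA_jB_\e$.

Over each tile whose parent is $Q$, select $L_{j+1}/L_j$ cells contained in $K^\circ$, all of them disjoint. This can be done greedily if $\lambda$ is small. Indeed, by periodicity of the laminate there are at least $c/\lambda$ admissible centers over each tile. Only cells over $C$ tiles can interfere, and each of them excludes at most $C$ centers.

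Each tile of $\mathcal Q_j$ now carries either $0$ or $L_j$ cells. The occupied tiles lie in a fixed bounded set, and they include all those centered in the middle half of the initial tile. So their total volume is bounded above and below. Choose $r_j=c\lambda^jh_j^d$ with $B_{2r_j}(x)\subset K$ for all $x\in K^\circ$, and note that $r_{j+1}\ge\theta r_j$. The total volume of the cells tends to zero, so $u_j\to u$ a.e. Let $E_0$ be the compact set of points lying in a cell of every generation.

Step 3. Entropy production. In a cell $K$ of generation $j$, the measure $\mu^v[u_{j+1}]$ vanishes unless $v_j\le v\le v_j+(d+1)h_j$. In that case its mass is at most $C\lambda^{j(d-1)}|\det A_j|\le Cq_jh_j^d$, by scaling. There are at most $CL_j/q_j$ cells. By \eqref{Lh}, step $j$ therefore adds at most $C/S_j$ to the mass of $\mu^v$, and only for such $v$.

For fixed $v$ this happens for a bounded number of indices in each sweep, because $|v_{j+1}-v_j|=\kappa h_j$ and $h_{j+1}/h_j\to1$. Since $\log(S_j/S_{j-1})\ge h_j$, each sweep multiplies $S_j$ by at least a fixed factor larger than one. The total is thus bounded uniformly in $v$, and Lemma \ref{crit} applies.

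Step 4. Behavior on $E_0$. Let $x\in E_0$ lie in the cell $K$ of generation $j$, and let $i>j$. On $K$, outside the cells of generation $i$, we have $|u-v_j|\le C(i-j)h_j$. A line parallel to $e_d$ meets at most $C2^{i-j}$ cells of generation $i$ inside $K$, each in a segment of length at most $Cr_i$. So these cells fill a fraction at most $C(2\lambda)^{i-j}$ of $B_{r_j}(x)$. Summing over $i$,
\[
\fint_{B_{r_j}(x)}|u-v_j|\le Ch_j .
\]
Since $r_{j+1}\ge\theta r_j$, the mean oscillation vanishes at $x$. Since $v_j$ does not converge, $x\in S_u$.

Step 5. Size of $E_0$. Let $\sigma\ne0$ be a weak limit point of the measures $q_iL_i^{-1}\sum_K\delta_{x_K}$, where $K$ ranges over generation $i$. It is supported in $E_0$. A ball of radius $r\in[r_{j+1},r_j)$ meets the descendants of at most one cell of generation $j$. At most $L_i/L_j$ of these descendants lie over each tile of $\mathcal Q_i$. As $\omega(r)\ge c\alpha_j^d$, we obtain
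\[
\sigma(B_r(x))\le Cr^{d-1}/L_j\le Cg(r)/S_j=o(g(r))
\]
uniformly in $x$. Thus $\sigma$ vanishes on sets which are $\sigma$-finite for $\H^g$, and in particular on $J$. Any compact $E\subset E_0\setminus J$ with $\sigma(E)>0$ has the required properties.\qed

\section{Entropy production outside the jump set}\label{S6}
In this section $d\ge3$, $\Omega=(0,1)\times\R^{d-1}$, and $f=(v,F(v))$ is smooth and satisfies (GN).

\subsection{Cascades of shocks}
A \emph{shock} is a triple $S=(a,b,n)$ with $0\le a<b\le1$, $n\ne0$ and $n\cdot(f(b)-f(a))=0$. Its \emph{profile} is
\[
P_S(v)=n\cdot(f(b)-f(v))\,\mathbf 1_{(a,b)}(v).
\]
Every nonzero element of $\mathcal V:=\operatorname{span}(1,f_1,\dots,f_d)$ vanishing at $a$ and $b$ defines a shock in this way. A \emph{refinement} replaces $S$ by two shocks $S',S''$ with $P_S=P_{S'}+P_{S''}$, in one of two ways:
\begin{itemize}
\item \emph{splitting} into $(a,c,n)$ and $(c,b,n)$, where $c\in(a,b)$ and $P_S(c)=0$;
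\item \emph{wrinkling} into $(a,b,n')$ and $(a,b,n'')$, where $n=n'+n''$ with $n',n''$ linearly independent.
\end{itemize}

\begin{definition}
A \emph{cascade} is a sequence of finite lists of shocks $\mathcal S_k$ with sublists $\mathcal A_k$ of \emph{active} shocks. We require that $\mathcal S_0=\mathcal A_0=\{S_0\}$, that $\mathcal S_{k+1}$ arises from $\mathcal S_k$ by finitely many refinements, that $\mathcal A_{k+1}$ consists of descendants of $\mathcal A_k$, and that
\begin{itemize}
\item[(C1)] $\sup_{k,v}\sum_{S\in\mathcal S_k}|P_S(v)|<\infty$;
\item[(C2)] $\ell_k:=\max_{\mathcal A_k}(b-a)\to0$;
\item[(C3)] $M:=\int P_{S_0}>0$ and $\sum_{\mathcal S_k\setminus\mathcal A_k}\|P_S\|_{L^1}\le M/4$ for all $k$.
\end{itemize}
\end{definition}

\begin{proposition}\label{casc}
If $f$ admits a cascade, there is a bounded weak solution on $\Omega$ with finite entropy production for which $\mu_{v^2/2}$ is not concentrated on any $(d-1)$-rectifiable set.
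\end{proposition}

By (N) and Baire's theorem we can fix $\bar v>1$ with $n\cdot(f(\bar v)-f(a))\ne0$ for all shocks occurring in the cascade. A \emph{polyhedral solution} is a weak solution with values in $[0,\bar v]$ which is constant on each piece of a finite partition into convex polyhedra.

A \emph{facet} of type $S=(a,b,n)$ is a finite union $\Phi$ of compact $(d-1)$-dimensional polytopes orthogonal to $n$, near which $u=b$ on the side into which $n$ points and $u=a$ on the other side. With $m_\Phi:=|n|^{-1}\H^{d-1}\llcorner\Phi$ we have $\mu^v[u]\llcorner\Phi=P_S(v)m_\Phi$.

We shall realize a refinement by coating a facet with a thin layer. The flux carried by the layer must be supplied and removed through tubes, and the next lemma makes these tubes cheap.

\begin{lemma}\label{focus}
Let $v\in[0,1]$ and $e=f(\bar v)-f(v)$. Let $\Sigma\subset\R^d/\R e$ be a polyhedral set contained in a parallelepiped of volume $\mathsf V$. Then there is a polyhedral solution on $\R^d$ which, outside a bounded set, equals $\bar v$ on two opposite half-cylinders parallel to $e$ and equals $v$ elsewhere. The section of either prescribed half-cylinder is $\Sigma$, and the other section has perimeter at most $C\mathsf V^{(d-2)/(d-1)}$, with $C=C(f,v,\bar v)$.
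\end{lemma}
\begin{proof}
Complete $e$ to a basis by vectors $e_i=f(w_i)-f(v)$ with $w_i\in[0,\bar v]$, and write $x=\alpha e+\sum y_ie_i$. Suppose that $\Sigma$ and $\Sigma'$ meet each line parallel to the $y_1$-axis in the same length. Let $m=\int_{-\infty}^{y_1}\mathbf 1_\Sigma$, and define $m'$ likewise. Translate $\Sigma'$ along $y_1$ so that $m'\le m$, and set
\[
\phi=\max(m',\min(-\alpha,m)).
\]
The field $\partial_{y_1}\phi\,e-\partial_\alpha\phi\,e_1$ is divergence free and takes values in $\{0,e,e_1\}$. Outside a bounded set it equals $\mathbf 1_\Sigma e$ for $\alpha<0$ and $\mathbf 1_{\Sigma'}e$ for $\alpha>0$. Adding $f(v)$ gives a solution joining the two sections. Such moves can be made in any coordinate direction and concatenated.

Coordinate shears are moves of this kind, and they generate $SL_{d-1}(\R)$. So we can first bring $\Sigma$ into a coordinate cube of volume $\mathsf V$. Then we push the set against the lower face of the cube in each coordinate direction in turn. The result is polyhedral and meets every coordinate line in an interval, which gives the perimeter bound. The symmetry $x\mapsto-x$ exchanges the two ends.
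\end{proof}

Distances between measures are taken in the dual norm of bounded Lipschitz functions.

\begin{lemma}\label{coat}
Let $u$ be a polyhedral solution on $\Omega$ with disjoint facets $\Phi_0,\dots,\Phi_l$. Let $(S',S'')$ be a refinement, occurring in the cascade, of the type of $\Phi_0$. For every $\e>0$ there is a polyhedral solution $u'$ with $\|u'-u\|_{L^1}\le\e$ which has disjoint facets $\Phi',\Phi''$ of types $S',S''$ and $\Phi_i'\subset\Phi_i$ $(i\ge1)$ of unchanged types, such that:
\begin{enumerate}
\item $m_{\Phi'}$ and $m_{\Phi''}$ are within $\e$ of $m_{\Phi_0}$, and $m_{\Phi_i'}$ is within $\e$ of $m_{\Phi_i}$;
\item up to a set of area $\e$, the jump set of $u'$ outside its facets is contained in the jump set of $u$ outside its facets.
\end{enumerate}
\end{lemma}
\begin{proof}
We call \emph{trajectories} the flow lines of the divergence free field $G=f(\bar v)-f(u)$ in $\{u<\bar v\}$. Along them $x_1$ increases and the slope is bounded. They cross $\Phi_0$ transversally. Replacing $u$ by $\bar v$ on a tube of trajectories creates no divergence along the tube.

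Step 1. Reduction. For small $\delta$, the segments of trajectories extending by $\delta$ in $x_1$ on both sides of $\Phi_0$ form an embedded prism in which $u$ is the planar shock. Discarding a small area, cut $\Phi_0$ into finitely many disjoint pieces of diameter less than $\delta$. Then no trajectory meets a piece twice.

We treat the pieces one after the other. Outside the prism over the piece being treated, we will only set $u=\bar v$ on arbitrarily thin tubes of trajectories. This removes an arbitrarily small area from the other facets and pieces, and leaves the prism over the rest of each untreated piece unchanged. So it suffices to treat one piece $\Phi$, which lies in $\{n\cdot x=0\}$, say.

For a.e.\ point of $\Phi$ the trajectory avoids the $(d-2)$-skeleton of the partition. It also crosses only finitely many faces before leaving $\Omega$. Indeed, the map from one crossing to the next is injective and preserves the flux of $G$. The iterated images of the set of points with infinitely many crossings are disjoint, because no trajectory returns to $\Phi$, and they lie in a bounded region, where the total flux through the faces is finite.

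Hence $\Phi$ is, up to a small area, a finite disjoint union of parallelepipeds $Q$, of any prescribed orientation, on each of which all trajectories cross the same faces. The tube through a polyhedral set $Z\subset Q$ has lateral area at most $C_Q\operatorname{Per}(Z)$. Its volume and its sections are at most $C_Q\H^{d-1}(Z)$.

Step 2. A model. For a splitting at $c$, let $D=\{-1<n\cdot x<0\}$. For a wrinkling, let $c=b$ and
\[
D=\{n\cdot x<0,\ \lceil n'\cdot x\rceil+\lceil n''\cdot x\rceil\ge1\}.
\]
In both cases, putting the value $c$ on $D$ replaces the planar shock by faces of types $S'$ and $S''$. For each of the two types, the weighted area per period equals that of the plane.

Let $\beta=\pm(f(c)-f(a))$ and $e=\pm(f(\bar v)-f(a))$, with the common sign chosen so that $n\cdot e<0$. Write $n^\perp=\R\beta\oplus Y$ and $x=\alpha\beta+y+ze$. The set $D$ lies in a layer $\{0<z<C\}$, is invariant in $\alpha$, and is periodic in $y$ with a cell $Y_0$. For a large integer $N$ let $\Sigma=\{(y,z):y\in NY_0,\ y+ze\in D\}$. Modify the planar shock by putting
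\begin{align*}
&c\quad\text{on the \emph{needle} }\{(y,z)\in\Sigma,\ 0<\alpha+z<L\},\\
&\bar v\quad\text{on }\{(y,L-\alpha)\in\Sigma,\ \alpha+z>L\}\ \text{ and on }\ \{(y,-\alpha)\in\Sigma,\ \alpha+z<0<z\}.
\end{align*}
Continue the last tube along the trajectories into $\{z<0\}$. The sections match on the two joints $\{\alpha+z=0\}$ and $\{\alpha+z=L\}$, and $f(c)-f(\bar v)$ is tangent to the joints. So this is a weak solution.

Outside the layer, insert Lemma \ref{focus} into both tubes, with $\mathsf V=CN^{d-2}$. They now continue with sections of perimeter at most $CN^{(d-2)^2/(d-1)}$. Apart from the needle, the whole modification stays within a distance $\rho=\rho(N)$ of the trajectories through the \emph{end points} $0$ and $L\beta$.

Step 3. Many needles. Inside the layer the modification stays in the slab $\{y\in NY_0\}$. So translates of it into different slabs of the lattice are disjoint, provided their end points are $C\rho$ apart. We arrange this by shifting the needles along $\beta$ by multiples of $C\rho$, according to the residue of their lattice index modulo an integer larger than $C\rho$.

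Scale by a small factor $s$, and fill each $Q$ with $O((Ns)^{2-d})$ such needles, leaving a margin of width $C(N)s$. Continue the thin tubes along the trajectories of $G$ up to $\partial\Omega$. By Step 1 they are disjoint and do not return to the prism over $\Phi$. The resulting $u'$ is a polyhedral solution.

The faces of types $S',S''$ of the needles, slightly trimmed, form $\Phi'$ and $\Phi''$. As $s\to0$ their weighted areas converge to $m_\Phi$ restricted to the union of the sets $Q$. The remaining new interfaces have the following total areas:
\begin{itemize}
\item $O(1/N)$ for the side walls of the needles;
\item $O(C(N)s)$ for the joints and the focusing parts;
\item $O\big(N^{2-d+(d-2)^2/(d-1)}\big)=O\big(N^{-(d-2)/(d-1)}\big)$ for the thin tubes.
\end{itemize}
The modified volume and the total section of the tubes are $O(s)$. We conclude by choosing $N$ large and then $s$ small.
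\end{proof}

\begin{proof}[Proof of Proposition \ref{casc}]
Start from the planar shock $S_0$ on a hyperplane $\Pi$, with a facet of weighted area one. Perform the refinements by Lemma \ref{coat}, with tolerances of small sum $\e$. We obtain solutions $u_k$ having a facet for each $S\in\mathcal S_k$, with weighted area measure $m_S^k$. Outside these facets and $\Pi$, the jump set of $u_k$ has area at most $\e$. By (C1) and Lemma \ref{crit}, the $u_k$ converge to a weak solution $u$ with finite entropy production.

Let $\lambda$ be a weak limit point of $\lambda_k=\sum_{\mathcal A_k}(\int P_S)\,m_S^k$. Recall that $\mu_{v^2/2}=\int_0^{\bar v}\mu^v\,dv$ and $\sum_{\mathcal S_k}P_S=P_{S_0}$. By (C3),
\begin{equation}\label{mass}
|\lambda|(\Omega)\ge\tfrac34M-C\e,\qquad|\mu_{v^2/2}-\lambda|(\Omega\setminus\Pi)\le\tfrac14M+C\e .
\end{equation}

We impose one more condition on the tolerances. Once $u_k$ is built, choose $r_k\in(0,1)$ so small that a ball of radius $2r_k$ meets at most one facet, and does so within a single hyperplane. Require the later tolerances to have sum at most $r_k/k$. Since $\|P_S\|_{L^1}\le C|n|(b-a)^2$, every such ball satisfies
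\[
\sum_{\mathcal A_k}\|P_S\|_{L^1}\,m_S^k(B_{2r_k})\le C\ell_k^2r_k^{d-1}.
\]
The numbers $N_k=\sum_{\mathcal S_k}\|P_S\|_{L^1}$ increase to a limit $N_\infty$, which is finite by (C1).

Let $\Gamma$ be a compact piece of a Lipschitz hypersurface and $\varphi=(1-\operatorname{dist}(\cdot,\Gamma)/r_k)_+$. If $S'\in\mathcal S_j$ descends from $S\in\mathcal S_k$, then $\int\varphi\,dm^j_{S'}\le\int\varphi\,dm_S^k+1/k$. Covering $\Gamma$ by $C_\Gamma r_k^{1-d}$ balls of radius $r_k$, we obtain for $j>k$
\[
\int\varphi\,d|\lambda_j|\le C_\Gamma\ell_k^2+C(N_\infty-N_k)+N_\infty/k .
\]
Letting $j\to\infty$ and then $k\to\infty$ gives $|\lambda|(\Gamma)=0$.

By \eqref{mass}, $|\mu_{v^2/2}|$ gives mass at least $M/2-C\e>0$ to the complement of any countable union of Lipschitz hypersurfaces. Finally, a measure which is the divergence of a bounded field does not charge $\H^{d-1}$-negligible sets \cite{CF}.
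\end{proof}

\subsection{Proof of Theorem \ref{T3}}
It remains to exhibit the cascades.

\begin{proof}[Proof of \textup{(a)}]
Step 1. The flux. Let $\delta_k=\delta(3/4)^k$ with $\delta$ small, and let $\mathcal I_0=\{[0,1]\}$. For $I\in\mathcal I_k$, let $I^\circ$ be the concentric interval of length $(1-\delta_k)|I|$. Choose two disjoint compact intervals $I_\pm$ of length $(1-2\delta_k)|I|/2$ in the interior of $I^\circ$. These form $\mathcal I_{k+1}$. Let $\mathcal C$ be the limiting Cantor set.

Choose smooth functions $\phi_I$ with values in $[-\delta_k,1]$, equal to $1$ on $I^\circ$ and to $-\delta_k$ at the ends of $I$. Choose smooth functions $\psi_I$ supported in the interior of $I^\circ$, with $|\psi_I|\le1+2\delta_k$ and $\psi_I=\pm(2\phi_{I_\pm}-1)$ on $I_\pm$. Let $\zeta_k$ alternate between the first two basis vectors of $\R^{d-1}$, and set
\[
F^0=\zeta_{-1}\phi_{[0,1]}+\sum_{k\ge0}\e_k\zeta_k\sum_{I\in\mathcal I_k}\psi_I ,
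\]
with $\e_k$ decreasing so fast that $F^0\in C^\infty$ and $\e_{k+1}\ll\delta_k\e_k$. The $k$-th term is constant on the intervals of $\mathcal I_{k+2}$. In particular $(F^0)'=0$ on $\mathcal C$.

Let $\gamma\in C^\infty(\R)$ satisfy $\gamma(0)=0$, $\gamma'>0$ off $\mathcal C$, and have oscillation at most $\e_{k+1}$ on each $I\in\mathcal I_k$. One can take for $\gamma'$ a sum of small bumps, one on each component of $\R\setminus\mathcal C$. Put $F=F^0+tF^1$, where $(F^1)'=(\gamma,\gamma^2,\dots,\gamma^{d-1})$.

Off $\mathcal C$, the Wronskian $\det W$ is a polynomial in $t$ whose leading coefficient is a nonzero multiple of $(\gamma')^{d(d-1)/2}$. By Fubini's theorem we can fix $t\in(0,1)$ with $\det W\ne0$ a.e.\ off $\mathcal C$. At a.e.\ point of $\{\xi\cdot f'=0\}$ all derivatives of $\xi\cdot f'$ vanish, so this set is negligible off $\mathcal C$. On $\mathcal C$ it is finite, because $\gamma$ is injective. Thus (GN) holds.

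By construction, on each $I\in\mathcal I_k$ the function $\zeta_k\cdot F/\e_k$ equals $\psi_I$ plus an affine function, up to an error $O(\e_{k+1}/\e_k)$. Likewise $\mathcal V$ contains a function within $\delta_0$ of $\phi_{[0,1]}$ on $[0,1]$.

Step 2. The cascade. We construct one active shock for each $I\in\mathcal I_k$, with $I^\circ\subset[a,b]\subset I$ and profile $P$ satisfying $|P-\phi_I|\le\delta_k$ on $[a,b]$. For $k=0$ we take the function just mentioned, between two of its zeros.

Given $P$, Step 1 provides $R\in\mathcal V$ vanishing at $a$ and $b$ with $|R-\psi_I|\le\delta_k/2$ on $[a,b]$. Wrinkle into $P_\pm=(P\pm R)/2$. On $I_\pm$ we have $|P_\pm-\phi_{I_\pm}|\le\frac34\delta_k=\delta_{k+1}$. So $P_\pm$ has a zero in $I_\pm$ on each side of $I_\pm^\circ$. Split at these zeros and declare the middle part active.

Condition (C2) is clear. Condition (C1) follows from $|P_+|+|P_-|=\max(|P|,|R|)\le|P|+4\delta_k$. Finally, $P_\pm=O(\delta_k)$ on $I_\mp^\circ$, and $I\setminus(I_+^\circ\cup I_-^\circ)$ has measure $O(\delta_k|I|)$. So the parts declared inactive have $L^1$ norm $O(\delta_k|I|)$. This gives (C3) for small $\delta$.
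\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Now $\mathcal V$ is the space of polynomials of degree at most $d$. Let $\mathcal U_r$ be the complex $r$-neighborhood of $[-1,1]$, and let $K$ be a large absolute constant. Call a profile \emph{good} if, after mapping $[a,b]$ affinely onto $[-1,1]$, it is a positive multiple of $(1-s^2)^2Q(s)$, where $Q$ is a real polynomial with
\[
\deg Q\le d-4,\qquad Q(0)=1,\qquad Q\ne0\ \text{ and }\ |Q'/Q|\le K\ \text{ on }\mathcal U_{3/10}.
\]
We show that for large $d$ a good profile can be refined into four good profiles, on intervals shorter by a factor at least $3/2$. Starting from $Q=1$ and keeping all shocks active then gives a cascade, since all profiles are nonnegative and add up to $P_{S_0}$.

Let $B(s)=(s-\frac13)^2+(s+\frac13)^2$, whose zeros are $\pm i/3$. The functions $Q/B$ satisfy $|(Q/B)'|\le(K+K_1)|Q/B|$ on $\mathcal U_{3/10}$, with $K_1$ absolute. Hence they are uniformly bounded above and away from zero there. By the theorems of Montel and Runge, for every $\eta>0$ there is a degree $D=D(K,\eta)\ge1$, independent of $d$, such that each $Q/B$ is within $\eta$ on $\mathcal U_{1/4}$ of a real polynomial $p$ of degree at most $D$.

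Let $d\ge D+6$. Write
\[
Q-Bp=(s-\tfrac13)^2E_++(s+\tfrac13)^2E_-,
\]
where $E_-$ is the affine function determined by Hermite interpolation at $s=1/3$. Then $\deg E_+\le d-6$. By Cauchy's estimates and the maximum principle, $E_\pm=O(\eta)$ on $\mathcal U_{1/4}$. For small $\eta$ the polynomials $L_\pm=p+E_\pm$ are therefore positive on $[-1,1]$, and on $\mathcal U_{1/5}$ they do not vanish and satisfy $|L_\pm'/L_\pm|\le K+K_1+1$.

Wrinkle into the profiles $(1-s^2)^2(s\mp\frac13)^2L_\pm$ and split them at $\pm\frac13$. On each of the four pieces, rescaled to $[-1,1]$, the new polynomial $Q$ is a multiple of $(s-s_*)^2L_\pm(\vartheta s+s_0)$. Here $|s_*|\in\{2,5\}$ and $\vartheta\le2/3$, and $s\mapsto\vartheta s+s_0$ maps $\mathcal U_{3/10}$ into $\mathcal U_{1/5}$. So the new $Q$ has degree at most $d-4$, and on $\mathcal U_{3/10}$
\[
|Q'/Q|\le3+\tfrac23(K+K_1+1)\le K,
\]
provided $K\ge2K_1+11$.
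\end{proof}

\end{document}
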